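\documentclass{amsart}
\usepackage{amsthm,amssymb,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\LL{\mathbb{L}}
\newcommand\h{\mathfrak{h}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fb{\mathfrak{b}}
\newcommand\fk{\mathfrak{k}}
\newcommand\cD{\mathcal{D}}
\newcommand\cG{\mathcal{G}}
\newcommand\cJ{\mathcal{J}}
\newcommand\cN{\mathcal{N}}
\newcommand\cR{\mathcal{R}}
\newcommand\cT{\mathcal{T}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\sA{\mathsf{A}}
\newcommand\sH{\mathsf{H}}
\newcommand\sJ{\mathsf{J}}
\newcommand\sO{\mathsf{O}}
\newcommand\sP{\mathsf{P}}
\newcommand\sQ{\mathsf{Q}}
\newcommand\sS{\mathsf{S}}
\newcommand\sT{\mathsf{T}}
\newcommand\sW{\mathsf{W}}
\newcommand\one{\mathbf{1}}
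\DeclareMathOperator\Sp{Sp}
\DeclareMathOperator\SO{SO}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\Tor{Tor}
\DeclareMathOperator*{\hocolim}{hocolim}

\title{The Stable Rational Homology of the Jacobian Locus in Siegel Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hain's topological Schottky problem asks for the topology of the closure $\cJ_g^c$ of the locus of jacobians in the Siegel space $\h_g$. We compute $H_k(\cJ_g^c,\QQ)$ as a representation of $\Sp_g(\ZZ)$ when $g$ is large compared to $k$. All of this homology is accounted for by jacobians with elliptic factors. It vanishes in exactly ten positive degrees and is infinite-dimensional in all the others. We also construct explicit cycles which show that $H_5(\cJ_g^c,\QQ)$ is infinite-dimensional for every $g\geq 4$.
\end{abstract}
\maketitle

\section{Introduction}

The problem of describing the period matrices of genus $g$ curves goes back to Riemann and Schottky. Their closure $\cJ_g^c$ is an analytic subvariety of the Siegel space $\h_g$. It is all of $\h_g$ when $g\leq 3$, and it is the zero locus of a polynomial in the thetanulls when $g=4$.

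The contractibility of $\cJ_2^c$ underlies Mess's description of the genus 2 Torelli group \cite{mess} and Kordek's description of the zero locus of a genus 2 theta function \cite{kordek}. Hain identified the unknown topology of $\cJ_g^c$ as a basic obstacle to such arguments in higher genus. He called the determination of its homotopy type and cohomology the \emph{topological Schottky problem} \cite{hain}. In this paper we compute its rational homology in large genus.

Let $H=\ZZ^{2g}$ with its symplectic form. A \emph{plane} is a unimodular sublattice $\beta\subset H$ of rank 2. If $a,b$ is a symplectic basis of $\beta$, put $\theta_\beta=a\wedge b$. For $j\geq 1$ consider the map
\[
\mu_j: E_j=\bigoplus_{\beta}\Sym^j\beta_\QQ\longrightarrow \Sym^jH_\QQ\otimes\Lambda^2H_\QQ,\qquad (\beta,u)\mapsto u\otimes\theta_\beta,
\]
and let $R_j$ be its kernel. Place $E_j$ in degree $2j+1$ and set
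\[
E=E_2\oplus E_4\oplus E_6\oplus\cdots,\qquad R=R_2\oplus R_4\oplus R_6\oplus\cdots.
\]
Let $\Lambda_\perp E\subset\Lambda E$ be the span of the products $(\beta_1,u_1)\wedge\cdots\wedge(\beta_p,u_p)$, $p\geq0$, in which the planes are mutually orthogonal.

\begin{theorem}\label{main}
Fix $k$. For all sufficiently large $g$, the $\Sp_g(\ZZ)$-module $H_k(\cJ_g^c,\QQ)$ is isomorphic to the degree $k$ part of $\Lambda R\cap\Lambda_\perp E$.
\end{theorem}

For example, $H_5(\cJ_g^c,\QQ)\cong R_2$ and $H_9(\cJ_g^c,\QQ)\cong R_4$ in large genus.

\begin{corollary}\label{cor}
Fix $k>0$. For all sufficiently large $g$, the space $H_k(\cJ_g^c,\QQ)$ is zero if $k\in\{1,2,3,4,6,7,8,11,12,16\}$ and is infinite-dimensional otherwise.
\end{corollary}

This is very different from the behavior of Torelli space. Gaifullin \cite{gaifullin} recently proved that the homology of Torelli space is finitely generated in degrees at most $g-2$. Combined with the work of Kupers and Randal-Williams \cite{krw}, this determines its stable rational cohomology. We use their results in the proof of Theorem \ref{main}.

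Our proof gives no explicit bound on $g$ and no information about torsion. The following statement is proved independently and applies in every genus in which $\cJ_g^c\neq\h_g$.

\begin{theorem}\label{cycles}
If $i\geq 1$ and $g\geq 2i+2$, then $H_{4i+1}(\cJ_g^c,\QQ)$ is infinite-dimensional.
\end{theorem}

The paper is organized as follows. Section 2 collects background. The product of abelian varieties makes the chains on the spaces $\cJ_g^c$ into a commutative algebra, and our plan is to compare its cotangent complex with that of the corresponding algebra for Siegel space. Section 3 develops the representation theory that this requires. In Section 4 we build a model of the algebra out of trees of pointed curves. The model has the right generators in every genus except 1, where the translations of an elliptic curve produce an error. This error is the source of $E$.

Sections 5--7 contain the homological computations. The key results are Propositions \ref{twisted} and \ref{identify}, which determine the cotangent complex of the model. In Section 8 we construct the cycles that prove Theorem \ref{cycles}.

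Several ideas come from elsewhere. Cell structures on algebras of moduli spaces are used in \cite{gkrw}, and a related filtration by genus of the modular operad of surfaces appears in \cite{steinebrunner}. Lemma \ref{tor} is a cyclic version of Hoang's formula for the cotangent complex of an operad \cite{hoang}. The proof of Lemma \ref{position}(b) uses a trick of Scorichenko, in the form developed by Djament \cite{djament}.

\section{Background Material}

Chains and homology are always rational. We use normalized singular chains $C_*$ with the shuffle product. The shift $[n]$ raises degrees by $n$.

\subsection{Representations of the Symplectic Group}
A \emph{lattice} is a finitely generated free abelian group with a unimodular alternating form, and its genus is half its rank. Sublattices are understood to be unimodular. We write $t_x$ for the transvection along a vector $x$.

For a partition $\lambda$, let $S_\lambda$ be the Schur functor, and let $V_\lambda(H)\subset S_\lambda H_\QQ$ be the irreducible representation of traceless tensors. A representation of $\Sp(H)$ is \emph{algebraic} if it is a finite sum of these. We use the following standard facts, for $H\subset H'$ of large genus.
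\begin{itemize}
\item $V_\lambda(H)$ occurs in $V_\nu(H')$ only if $\lambda\subset\nu$, and it occurs once if $\lambda=\nu$.
\item If $V_\lambda(H)$ has a nonzero vector fixed by $\Sp(H_0^\perp)$, then $\lambda$ has at most $\operatorname{rank}H_0$ rows.
\item For $x\neq0$, the operator $t_x-1$ is nilpotent of order $\lambda_1+1$ on $V_\lambda(H)$.
\item $S_{j+1,1}H_\QQ\cong V_{j+1,1}(H)\oplus V_j(H)$.
\end{itemize}
The image of $\mu_j$ is the summand $F_j=S_{j+1,1}H_\QQ$ of its target. Indeed, $\Sym^j\beta_\QQ\otimes\Lambda^2\beta_\QQ=S_{j+1,1}\beta_\QQ$, and the tensors $a^j\otimes(a\wedge b)$ with $\langle a,b\rangle=1$ span $F_j$ by homogeneity and Zariski density.

The next criterion is the one used in \cite{gaifullin}.

\begin{lemma}\label{criterion}
Let $g\geq2$. A finitely generated $\QQ[\Sp_g(\ZZ)]$-module on which all transvections act locally unipotently is algebraic.
\end{lemma}
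\begin{proof}
By Tavgen's theorem \cite{tavgen}, $\Sp_g(\ZZ)$ is a finite product of cyclic groups generated by transvections. So the module is finite-dimensional. By \cite{bms}, it is a sum of tensor products of an algebraic representation and a representation with finite image. The second factors are trivial, since transvections act unipotently and generate the group.
\end{proof}

We also use Borel's theorem \cite{borel}. In a range of degrees that grows with $g$, the group $H_*(\Sp_g(\ZZ),V_\lambda)$ vanishes for each fixed $\lambda\neq\emptyset$, and $H^*(\Sp_g(\ZZ))$ is a polynomial algebra on the Chern characters $\mathrm{ch}_1,\mathrm{ch}_3,\ldots$ of the Hodge bundle.

\subsection{Torelli Spaces}
Let $T_g$ be the Torelli group, $\cT_g$ Torelli space, and $\cT_g^c$ the space of stable curves of compact type with a homology framing. A superscript $red$ denotes the locus of reducible curves or reducible abelian varieties. The period map $\cT_g^c\to\cJ_g^c$ is proper and identifies $\cT_g/\pm1$ with $\cJ_g^c-\cJ_g^{c,red}$; see \cite{hain}. Every point of $\cJ_g^c$ is uniquely a product of jacobians of smooth curves.

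\begin{theorem}[Looijenga \cite{looijenga}]\label{looijenga}
For $g\geq 2$, the pair $(\cT_g^c,\cT_g^{c,red})$ is $(g-2)$-connected.
\end{theorem}

\begin{theorem}[Gaifullin \cite{gaifullin}; Kupers and Randal-Williams \cite{krw}]\label{torelli}
Fix $k$. For large $g$, the representation $H_k(T_g)$ is algebraic, and the size $|\lambda|$ of its constituents is bounded independently of $g$.
\end{theorem}

\subsection{Sequences of Representations}
A \emph{sequence} is a functor from the groupoid of lattices to rational vector spaces. Sequences have an exact symmetric tensor product
\[
(M\otimes N)(H)=\bigoplus_{H=H_1\perp H_2}M(H_1)\otimes N(H_2),
\]
whose unit $\one$ is concentrated in genus 0. The constant sequence $A(H)=\QQ$ is a commutative algebra, generated in genus 1. An $A$-module is the same thing as a functor on lattices and isometric embeddings. Examples are $V_\lambda$, $E_j$, $F_j$, $R_j$ and $\sH^d:H\mapsto H_\QQ^{\otimes d}$. The module $E_j$ is free: it is the tensor product of $A$ with a sequence concentrated in genus 1.

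All complexes are bounded below, and \emph{all tensor products over algebras or categories are derived}. A commutative differential graded algebra is \emph{quasi-free} if its underlying graded algebra is $\Sym(G)$, with $G$ concentrated in positive genus. We regard $G$ as a complex by using the linear part of the differential. If the algebra maps to $A$, its \emph{cotangent complex} $\LL$ is its module of K\"ahler differentials tensored with $A$. This has the form $A\otimes G$. We define $\LL(A)$ by means of a quasi-free resolution. As usual in characteristic zero,
\begin{equation}\label{hkr}
A\otimes_{A\otimes A}A\simeq\Sym_A(\LL(A)[1]).
\end{equation}

A complex is \emph{negligible} if each of its homology groups vanishes in large genus. Van der Kallen and Looijenga \cite{vdkl} proved that the poset of proper nonzero sublattices of a genus $g$ lattice is $(g-2)$-spherical. The reduced bar complex is a shift of the reduced chain complex of this poset, so $\one\otimes_A\one$ is negligible.

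Finally, let $\sJ(H)$ be the chain complex of the locus $\cJ^c(H)$ of jacobians of compact type curves framed by $H$. The product of abelian varieties makes $\sJ$ a commutative differential graded algebra with $H_0(\sJ)=A$.

\section{Unipotent Modules}

Let $H_\infty$ be a countable orthogonal sum of planes. For an $A$-module $M$, let $M(H_\infty)$ be the colimit of $M(H)$ over the sublattices $H\subset H_\infty$. We call $M$ \emph{torsion} if $M(H_\infty)=0$, and \emph{unipotent} if all transvections act locally unipotently on $M(H_\infty)$. Both classes are closed under subquotients, extensions and direct sums.

A \emph{stable equivalence} is a map whose cone has torsion homology. Tensor products over $A$ preserve stable equivalences, as one sees by resolving the other factor by free modules.

\begin{lemma}\label{bounded}
Let $M$ be a finitely generated unipotent module without torsion. In large genus $M(H)$ is algebraic, with constituents of bounded size.
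\end{lemma}
\begin{proof}
The first claim is Lemma \ref{criterion}. In large genus, $M(H)$ is spanned by the images of the spaces $M(H_0)$, where $H_0$ has some fixed genus $g_0\geq2$. This bounds the number of rows of a constituent. Any vector lies together with $H_0$ in a sublattice of genus $g_0+1$. This bounds the order of nilpotence of $t_x-1$, and hence the length of the rows.
\end{proof}

Suppose that $M$ is a module over $A^{\otimes I}$, for a finite set $I$, whose values in large genus are algebraic with constituents of bounded size. By the branching rule, in large genus the constituents with $|\lambda|\geq d$ form a submodule. The graded quotients of this filtration are sums of modules
\begin{equation}\label{graded}
V_\lambda(H)\otimes_\QQ N_\lambda(g).
\end{equation}
Here the multiplicity spaces $N_\lambda(g)$ form a graded module over $\QQ[s_i:i\in I]$, where $s_i$ records the action of the genus 1 part of the $i$th copy of $A$.

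Two consequences will be useful. Every unipotent module is built from the modules $V_\lambda$ by extensions, filtered colimits and stable equivalences. Also, by induction on $|\lambda|$, in large genus each $V_\lambda$ is built from finitely many $\sH^d$ by cones, shifts and direct summands.

\subsection{Tensor Products}

\begin{lemma}\label{position}
Let $y$ and $z$ be finite subsets of $H_\infty$.
\begin{enumerate}
\item[(a)] The poset of sublattices $H$ with $z\subset H\subset y^\perp$ is empty or contractible.
\item[(b)] The map $\hocolim_{H\subset y^\perp}H_\QQ^{\otimes d}\to(y^\perp_\QQ)^{\otimes d}$ is a quasi-isomorphism.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $N\subset y^\perp$ be a subgroup of finite rank containing the members of a given nonempty finite subposet. Let $Z\subset N$ be the saturation of the span of $z$. Choose a sublattice $H'$ orthogonal to a sublattice containing $N$ and $y$. Choose a homomorphism $\phi$, with kernel $Z$, from $N$ onto an isotropic direct summand of $H'$. Then $\gamma=1+\phi$ is an isometric embedding $N\to y^\perp$ that fixes $z$.

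Every linear form on $\gamma N$ is given by pairing with a vector of $y^\perp$. Indeed, its restriction to $Z$ is represented in any member of the poset, and a form vanishing on $Z$ is represented in $H'$. So we can choose vectors in $y^\perp$ dual to a basis of $\gamma N$. By adding vectors from a further orthogonal sublattice, we make these mutually orthogonal. Together with $\gamma N$ they then span a unimodular sublattice $H''\subset y^\perp$. The inclusions
\[
H\subset H\oplus H'\supset\gamma H\subset H''
\]
contract the finite subposet inside the whole poset.

(b) Take $z=\emptyset$, and choose $d+1$ maps $\phi_0,\ldots,\phi_d$ as above, with values in mutually orthogonal summands of $H'$. For $S\subset\{0,\ldots,d\}$ put $\gamma_S=1+\sum_{s\in S}\phi_s$. Then
\[
\sum_S(-1)^{|S|}\gamma_S^{\otimes d}=0.
\]
For $S\neq\emptyset$, the group $\gamma_SN$ lies in a sublattice $H_S''\subset y^\perp$. Since $N$ is arbitrary, the map in (b) is onto.

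Now let $c$ be a cycle supported on sublattices of $N$, and suppose that it maps to zero in $N_\QQ^{\otimes d}$ if it has degree 0. It is homologous to its image under $H\mapsto H\oplus H'$. By the identity above, this image is homologous to a linear combination of the cycles $\gamma_Sc$ with $S\neq\emptyset$. Each $\gamma_Sc$ bounds, because it is supported on the poset of sublattices of $H''_S$, which has a largest element.
\end{proof}

\begin{proposition}\label{tensor}
If $M$ and $N$ are unipotent, then $M\otimes_AN$ has unipotent homology. So do $A\otimes_{A\otimes A}A$ and $\LL(A)$.
\end{proposition}
\begin{proof}
We work with functors on the groupoid of pairs $(H,x)$, where $x\in H$. The tensor product is defined as before, with $x$ split among the two summands. An ordinary sequence is regarded as concentrated at $x=0$. The operation $\widetilde M(H,x)=M(H)$ preserves tensor products, and $B=\widetilde A$ is an $A$-algebra. Call a complex of $A$-modules in this category \emph{good} if, for every $x$, the transvection $t_x$ acts locally unipotently on its homology at $(H_\infty,x)$.

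Let $B_p$ be spanned by the tuples $\mathbf x=(x_1,\ldots,x_p)$ whose entries lie in mutually orthogonal sublattices, graded by $x=\sum x_i$. The condition says that the primitive vectors underlying the nonzero $x_i$ form a basis of an isotropic direct summand, so it does not depend on the ambient lattice. Checking on free modules $C$ gives
\[
(B_p\otimes_AC)(H_\infty)\simeq\bigoplus_{\mathbf x}\hocolim_{H\subset\mathbf x^\perp}C(H).
\]
Take $C=B$. Then Lemma \ref{position}(a) and induction show that the $p$th tensor power $B^{(p)}$ of $B$ over $A$ is stably equivalent to $B_p$. Now let $C$ be concentrated at $x=0$. The transvection $t_x$ fixes each $x_i$ and fixes $\mathbf x^\perp$ pointwise. Hence $B^{(p)}\otimes_AC$ is good.

For the first claim we may assume that $M=\sH^d$ and $N=\sH^e$. When $x\neq0$, the space $H_\QQ^{\otimes d}$ has a natural finite filtration whose quotients are tensor powers of $x^\perp_\QQ$. By Lemma \ref{position}(b), $\widetilde M$ is therefore stably a finite extension of direct summands of complexes $B\otimes_AC$. The same holds for $\widetilde N$. The bar construction relative to $A$ builds $\widetilde{M\otimes_AN}=\widetilde M\otimes_B\widetilde N$ from the complexes
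\[
\widetilde M\otimes_AB^{(p)}\otimes_A\widetilde N,
\]
and these are good. This proves the first claim.

In the same way, $B\otimes_{B\otimes B}B$ is built from the good complexes $B^{(p+1)}\otimes_A(A\otimes_{A\otimes A}A)$. This proves the second claim, and the third follows from (\ref{hkr}).
\end{proof}

\subsection{Returning to Finite Genus}
Say that a complex $C$ of $A$-modules has \emph{finite type} if $\one\otimes_AC$ is negligible and each $C(H)$ has a resolution by finitely generated projective $\QQ[\Sp(H)]$-modules. This class is closed under cones, direct summands and $\otimes_A$. Since $\one\otimes_A\one$ is negligible, it is also closed under \emph{truncation}, that is, replacing $C(H)$ by zero in small genus. The tensor product over $A$ of a negligible complex and a complex of finite type is negligible.

Let $\Sym(G)$ be a quasi-free resolution of $A$. By (\ref{hkr}), $G[1]$ is a direct summand of $\one\otimes_A\one$. So $\LL(A)$ has finite type. The module $\sH^d$ is resolved by $H\mapsto H_\QQ^{\otimes d}\otimes\Sym(G)(H)$. This is a free graded $\Sym(G)$-module. Its generators are products of at most $d$ copies of $G$, each twisted by a tensor power of $H_\QQ$. So $\sH^d$ has finite type, and hence so do $V_\lambda$, $F_j$ and $R_j$.

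\begin{proposition}\label{finite}
Let $C$ have finite type and unipotent homology. Then each $H_k(C)$ agrees in large genus with a finite iterated extension of modules $V_\lambda$.
\end{proposition}
\begin{proof}
The lowest homology module $M$ is finitely generated. Lemma \ref{bounded} applies to its quotient by torsion. Consider the quotient of the filtration (\ref{graded}) with $|\lambda|$ smallest. Its multiplicity modules are finitely generated over $\QQ[s]$. So after truncation it is a finite sum of truncated modules $V_\lambda$, and it has finite type. Replace $C$ by the homotopy fiber of the map to this quotient.

After finitely many such steps, $M$ is torsion. It is still finitely generated, so a further truncation removes it. We then continue with the next homology module.
\end{proof}

\section{A Model Built from Trees of Curves}

\subsection{The Operad of Framed Curves}
Let $I$ be a nonempty finite set, and let $H$ have genus $g$ with $2g-2+|I|>0$. Let $\cN(I,H)$ be the space of $I$-pointed stable curves of compact type, framed by $H$, with two additional kinds of data: a tangent direction at each marked point, and a direction in the tensor product of the two tangent lines at each node. This is a manifold with corners, as in \cite{ksv}. The group $\Sp(H)$ acts freely on it. The quotient is a classifying space for the mapping class group $\Gamma_g^I$ of a surface whose boundary components are indexed by $I$.

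We put $\cN(I,0)=\SO(2)$ if $|I|=2$, and $\cN(I,0)=\emptyset$ if $|I|=1$. Two curves can be glued at marked points, and $\SO(2)$ acts by rotating directions. Thus $\sT=C_*(\cN)$ is a cyclic operad in complexes of sequences. We only use gluings that leave at least one marked point.

For a cyclic operad $\sO$, let $X(\sO)$ be spanned by the isomorphism classes of trees with at least one leg. The legs are unlabelled, each vertex is decorated by an element of $\sO$, and each internal edge has degree 1. We give $\Sym X(\sO)$ the differential
\begin{equation}\label{differential}
d[T]=[d_\sO T]+\sum_e\pm\bigl([T/e]-[T'_e][T''_e]\bigr).
\end{equation}
Here $T/e$ is obtained by contracting the edge $e$, and $T_e'$ and $T_e''$ are obtained by cutting it. If we label the legs and replace the product by formal gluing, the same formula defines the bar--cobar resolution $\sW\to\sO$. This is a quasi-isomorphism from an operad that is free as a graded operad.

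Suppose that $\sO$ maps to a commutative algebra $B$, so that gluing goes to multiplication. We obtain a map $\Sym X(\sO)\to B$ that kills all trees with more than one vertex.

Let $X$ be the part of $X(\sT)$ of positive genus. Let $\sP=\Sym(X)$ be the quotient of $\Sym X(\sT)$ in which each tree of genus 0 is replaced by its augmentation in $\QQ$. Since the spaces $\cN(I,H)$ are connected, $H_0(\sP)=A$. Taking jacobians gives a map $\sP\to\sJ$.

Write $X=X^+\oplus X^-$ for the eigenspaces of $-1\in\Sp(H)$. The ideal generated by $X^-$ is preserved by $d$, and it maps to zero in $\sJ$. So we have a quasi-free algebra $\sP^+=\Sym(X^+)$ and a map $\sP^+\to\sJ$.

\subsection{The Generators of the Model}

\begin{proposition}\label{generators}
If $H$ has genus $g\geq2$, the natural map $X(H)\to C_*(\cT_g^c,\cT_g^{c,red})$ is a quasi-isomorphism. If $\beta$ has genus 1, then
\[
H_*(X(\beta))\cong H_*(B(\beta_\RR/\beta))=\bigoplus_{j\geq0}\Sym^j\beta_\QQ[2j].
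\]
\end{proposition}
\begin{proof}
For $g\geq2$, let $\cR_n$ be the space of pairs consisting of a point of $\cT_g^c$ and a nonempty subset of the corresponding curve with at most $n$ elements. For $g=1$, let $\cR_n$ be the space of such subsets of framed elliptic curves, modulo translation, and let $\cR_n^{red}$ be empty. Put $\cR=\bigcup\cR_n$.

Contracting rational components gives maps $\cN(I,H)\to\cR_{|I|}$. Gluing on a genus 0 curve does not change the image point. Gluing two curves of positive genus gives a point of $\cR^{red}$. So we get a chain map $X(H)\to C_*(\cR,\cR^{red})$ that kills trees with more than one vertex. We claim that it is a quasi-isomorphism.

Filter the source by the number $n$ of legs and the target by the subspaces $\cR_n$. Let $N$ be the quotient of $\cN(\{1,\ldots,n\},H)$ by the rotations at the marked points. In the $n$th graded piece of the source, strings of bivalent genus 0 vertices form a bar construction over $C_*(\SO(2))$ along each edge and each leg. These bar constructions compute the chains on the quotients by the free circle actions. So the graded piece is quasi-isomorphic to the $S_n$-coinvariants of
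\[
\bigoplus_T C_*(N_T)[\#\text{edges of }T],
\]
where $N_T$ runs over the closed faces of $N$, including $N$ itself. This is the Mayer--Vietoris resolution of $C_*(N,\partial N)$. The map $N/S_n\to\cR_n$ is proper, and it takes the interior homeomorphically onto $\cR_n-(\cR_{n-1}\cup\cR_n^{red})$. The claim follows by excision.

The space of nonempty subsets with at most $n$ elements of a connected complex is $(n-2)$-connected \cite{tuffley}. For $g\geq2$, the result now follows by applying the Vietoris--Begle theorem to the proper maps $\cR_n\to\cT_g^c$. For $g=1$, the torus $\beta_\RR/\beta$ acts on its own space of finite subsets with finite stabilizers. So $\cR$ has the rational homology of $B(\beta_\RR/\beta)$.
\end{proof}

The quotient of $(\cT_g^c,\cT_g^{c,red})$ by $\Sp_g(\ZZ)$ is a pair of algebraic orbifolds. Together with Theorem \ref{looijenga}, this shows that $\LL(\sP)$ has finite type.

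\begin{lemma}\label{recognition}
A map from a quasi-free algebra $\Sym(G)$ to $\sJ$ is a quasi-isomorphism if $G(H)\to C_*(\cJ^c(H),\cJ^{c,red}(H))$ is a quasi-isomorphism for every $H\neq0$.
\end{lemma}
\begin{proof}
Filter the source by word length, and the target by the loci of abelian varieties with at least $p$ indecomposable factors.Both filtrations are finite in each genus. By uniqueness of the decomposition and excision, the $p$th graded piece of the target is quasi-isomorphic to the $p$th symmetric power of the first.
\end{proof}

By Proposition \ref{generators}, the map $\sP^+\to\sJ$ satisfies this hypothesis in every genus except 1.

\subsection{A Formula for the Cotangent Complex}
Let $\sO\to B$ be as above, and assume that $\sO$ has an identity that maps to 1. Let $\LL_B(\sO)=B\otimes X(\sO)$, with the linearization of the differential (\ref{differential}). Thus $\LL(\sP)$ is the quotient of $\LL_A(\sT)$ by the submodule generated by trees of genus 0.

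Define a category $\cD=\cD_\sO$ whose objects are the nonempty finite sets, with
\[
\cD(I,I')=\bigoplus_{f:I'\to I}\ \bigotimes_{i\in I}\sO\bigl(\{i\}\sqcup f^{-1}(i)\bigr).
\]
A morphism glues one piece onto each leg in $I$. Thus $\sO$ is a covariant $\cD$-module, and the constant functor $B$ is a contravariant one. Put $t(I)=\QQ^I$ and $\bar t(I)=\QQ^I/\QQ$. Pullback along $f$ makes $\sO\otimes t$ and $\sO\otimes\bar t$ into covariant modules.

\begin{lemma}\label{tor}
There is a quasi-isomorphism $\LL_B(\sO)[1]\simeq B\otimes_{\cD}(\sO\otimes\bar t)$.
\end{lemma}
\begin{proof}
First adjoin a formal identity to $\sO$ and to $\sW$. Since $\sW\to\sO$ is a quasi-isomorphism, we may compute over $\cD_\sW$. An element of $\sW$ is a sum of trees whose vertices are free generators, and the formal identity is a bare edge.

Let $\sW^v$ be spanned by such trees with a marked vertex. Let $\sW^e$ be spanned by such trees with a marked oriented edge or leg, where reversing the orientation changes the sign. There is a sequence of differential graded modules
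\[
0\to\sW^v\to\sW^e\to\sW\otimes\bar t\to0.
\]
The first map sends a vertex to the sum of its outgoing edges. The second sends an edge to the sum of the legs toward which it points. The sequence is exact because, tree by tree, it computes the cohomology of the tree relative to the nonempty set of ends of its legs.

The module $\sW^v$ is free on the generators of $\sW$, and $B\otimes_{\cD_\sW}\sW^v\simeq\LL_B(\sO)$. The module $\sW^e$ is the sign summand of the representable module $\cD_\sW(\{1,2\},-)$, so $B\otimes_{\cD_\sW}\sW^e\simeq0$. This proves the formula with the formal identity adjoined.

The original identity $e$ is an idempotent that acts as 1 on $B$. Splitting it off replaces each representable module by a direct summand, without changing its tensor product with $B$. The complementary summand $(1-e)\otimes\bar t$ of the coefficient module is projective, and its tensor product with $B$ is zero. So the formal identity can be discarded.
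\end{proof}

\section{Computing with Twisted Coefficients}

Let $V$ be a finite-dimensional rational vector space. For a sequence $M$, put
\[
\Phi M=\bigoplus_{g}\bigl(M(\ZZ^{2g})\otimes\Sym(\QQ^{2g}\otimes V)\bigr)_{\Sp_g(\ZZ)}.
\]
The functor $\Phi$ is symmetric monoidal. The degree in $V$ will be called the \emph{weight}. Let $\Phi A\to\QQ$ be the algebra map that kills positive weights and sends the generator of $A(\ZZ^{2g})$ to 1. Let $L=\LL_\QQ(\Phi\sT)$, and let $L_0\subset L$ be the subcomplex spanned by trees of genus 0.

\begin{proposition}\label{twisted}
The homology of $L/L_0$ is
\[
\QQ\oplus\Lambda^2V\oplus\bigoplus_{i\geq0}\QQ[4i+2]\oplus\bigoplus_{j\geq1}\bigl(S_jV\oplus S_{j+1,1}V\bigr)[2j].
\]
\end{proposition}

The proof takes up the rest of this section. We write $\sO$ for the homology operad of $\Phi\sT$, so that $\sO(I)=\bigoplus_gH_*(\Gamma_g^I,\Sym(H_\QQ\otimes V))$. Let $s_i$ be the operator that glues a two-pointed genus 1 curve onto the leg $i$.

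\subsection{The Stable Operad}
Let $\pi$ be the universal pointed curve over $B\Gamma_g^I$, and let $e$ be the first Chern class of its logarithmic dualizing sheaf. Let $v_i$ be the class in $H^1$ of the universal curve, with coefficients in $H_\QQ$, that is tautological on the fibers and vanishes on the $i$th section. For $f\in\Lambda^mV^*$ we obtain classes
\[
\kappa_{j,f}=\pi_*\bigl(e^jf(v_i)\bigr)\in H^{2j+m-2}\bigl(\Gamma_g^I,\Sym^m(H_\QQ\otimes V^*)\bigr).
\]
The class $\kappa_{1,1}$ is the constant $2g-2+|I|$. The differences $v_i-v_{i'}$ are pulled back from the base.

Fix $i\in I$. In each degree and weight, and for large $g$, the twisted cohomology of $\Gamma_g^I$ agrees with the free graded-commutative algebra on
\begin{itemize}
\item the classes $\kappa_{j,f}$ with $2j+m\geq2$ and $(j,m)\neq(1,0)$, and
\item the classes $\ell(v_i-v_{i'})$, where $i'\neq i$ and $\ell\in V^*$.
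\end{itemize}
For $|I|=1$ this is Kawazumi's theorem \cite{kawazumi}, combined with \cite{mw}. The general case follows by the method of \cite[Appendix B]{rw}. Apply the theorem of Cohen and Madsen \cite{cm} to surfaces mapping to $K(V,n)$, for a large odd $n$, with the map constant on each boundary circle and zero on the $i$th. The other boundary values contribute the second set of generators, by Leray--Hirsch. Now pass to the homotopy fiber of the classes $\kappa_{0,\ell}$. The result fibers over $B\Gamma_g^I$ with fiber $K(H_\QQ\otimes V,n-1)$, and in each weight its Serre spectral sequence has a single row.

To describe gluing, we use the notation of sets and groups for graded cocommutative coalgebras and Hopf algebras. Let $U=\Lambda V$, with $V$ primitive in degree 1. Let $K$ be the tensor product of $\QQ[\tau^{\pm1}]$ with the graded dual of the free algebra on the primitive symbols $\kappa_{j,f}$ listed above. The exponent of $\tau$ records $\kappa_{1,1}$. Both $U$ and $K$ are abelian groups, and $U$ acts on $K$ by translating the argument of $f$. As a $\Lambda V$-module, the space of indecomposables of $K$ is
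\begin{equation}\label{k}
\fk=\Lambda^{\geq2}V[-2]\oplus\bigoplus_{j\geq1}\Lambda V[2j-2].
\end{equation}

Let $K^{(n)}\subset K$ be the part in which the exponent of $\tau$ has the parity of $n$. Define
\[
\sO^\infty(I)=\bigl(K^{(|I|)}\times U^I\bigr)/U.
\]
To glue two elements, translate them so that the two legs have the same $U$-coordinate, and add the $K$-coordinates. The characteristic classes define a map $\sO\to\sO^\infty$. It is a map of operads: when $v$ is normalized to vanish at a node, $\kappa_{j,f}$ is the sum of the corresponding classes of the two sides. By the stable description above,
\begin{equation}\label{stable}
\sO(I)[s_i^{-1}]\cong\sO^\infty(I)\qquad\text{for each }i\in I.
\end{equation}

We note for later use that $s_i-s_{i'}$ is nilpotent on $\sO^\infty(I)$ in each degree and weight. Indeed, if we normalize the coordinate of $i'$ to be zero, this operator lowers the degree in the $i$th copy of $U$.

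\subsection{Localization}
Let $\cD^\infty$ be the category attached to $\sO^\infty$.

\begin{lemma}\label{localization}
There is an isomorphism $\Tor^\cD(\QQ,\sO\otimes\bar t)\cong\Tor^{\cD^\infty}(\QQ,\sO^\infty\otimes\bar t)$.
\end{lemma}
\begin{proof}
By (\ref{stable}), $\cD^\infty(I,-)$ is the colimit of copies of $\cD(I,-)$ under precomposition with $\prod_is_i$. So it is a flat $\cD$-module whose tensor product with $\QQ$ is $\QQ$. It follows that $\Tor^\cD(\QQ,-)$ and $\Tor^{\cD^\infty}(\QQ,-)$ agree on $\cD^\infty$-modules.

It remains to show that $\Tor^\cD(\QQ,N)=0$ when every $s_i$ acts locally nilpotently on $N$. The contravariant module $\QQ$ has a \v Cech resolution by the modules $I\mapsto\QQ[I^{p+1}]$. Let $\cD_*$ be the version of $\cD$ with pointed sets and pointed maps $f$. Comparing bar complexes gives
\[
\Tor^\cD(\QQ[I^{p+1}],N)=\Tor^{\cD_*}(\QQ[I^p],N).
\]
Form a category $\cD'_*$ by replacing $\sO$ with $\sO^\infty$ in the one tensor factor that contains the base points. Then $\QQ[I^p]$ is a $\cD'_*$-module, so it has a resolution by sums of modules $\cD_*'(-,I)$. By (\ref{stable}), each of these is the colimit of copies of $\cD_*(-,I)$ under composition with $s_*$. So it is flat, and its tensor product with $N$ is $N(I)[s_*^{-1}]=0$.
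\end{proof}

\subsection{The Stable Computation}
Abbreviate $\Tor^{\cD^\infty}(\QQ,N)$ to $\Tor(N)$, graded by total degree. Let $Y$ be a nonempty finite set, and let $G=\sO^\infty(\{1,2\})=K^{(2)}\rtimes U$.

The group $G^Y$ acts on $\cD^\infty(Y,I)\times\sO^\infty(Y)$. The action is free, because at least one of the pieces glued to $Y$ has a leg in $I$. Gluing identifies the quotient with $\sO^\infty(I)\otimes\QQ[Y^I]$. Therefore
\[
\Tor\bigl(\sO^\infty\otimes\QQ[Y^I]\bigr)\cong H_*\bigl(G^Y,\sO^\infty(Y)\bigr)\cong H_*\bigl(K_0^Y\rtimes U\bigr),
\]
where $K_0^Y$ is the kernel of the sum map $K^Y\to K$. The second isomorphism is Shapiro's lemma; the parity condition only changes the stabilizer by finite index, which does not affect its homology.

The composite is natural in $Y$. To see this, note that the left side is the homology of a category whose objects are elements of $\sO^\infty$ with legs labelled in $Y$. The composite is induced by a functor from this category to the groupoid of $K^Y\rtimes U$ acting on $K$. On morphisms, the functor adds up the $K$-coordinates of the pieces glued to the legs with each given label.

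We may therefore take $Y$ to be a simplicial $m$-sphere with finitely many simplices in each dimension. Below degree $2m$ we have
\[
H_*(Y^I)=\QQ\oplus t(I)[m],\qquad H_*(K_0^Y)=\Sym\bigl(\fk[m+1]\bigr)=\QQ\oplus\fk[m+1].
\]
A base point of $Y$ splits off the first summands. Letting $m$ grow, we find
\[
\Tor(\sO^\infty)=H_*(U),\qquad\Tor(\sO^\infty\otimes t)=H_*(U,\fk)[1].
\]
The Koszul resolution gives $H_*(U)=\bigoplus_{j\geq0}S_jV[2j]$ and $\Tor_j^{\Lambda V}(\QQ,\Lambda^{\geq2}V)=S_{j+1,1}V$. So by (\ref{k}),
\[
H_*(U,\fk)=\bigoplus_{j\geq0}\bigl(\QQ\oplus S_{j+1,1}V\bigr)[2j].
\]

The sequence $0\to\QQ\to t\to\bar t\to0$ now shows that $\Tor(\sO^\infty\otimes\bar t)$ lies in odd degrees. By Lemmas \ref{tor} and \ref{localization}, it is the second page of a spectral sequence converging to $H_*(L[1])$. This spectral sequence degenerates, and
\begin{equation}\label{L}
H_*(L)\cong\bigoplus_{j\geq0}\bigl(\QQ\oplus S_jV\oplus S_{j+1,1}V\bigr)[2j].
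\end{equation}

\subsection{The Contribution of Genus Zero}
The subcomplex $L_0$ has weight 0, so we may now assume that $V=0$. Let $L_{00}\subset L_0$ be spanned by the trees whose vertices are all bivalent. It is the reduced bar complex of $\SO(2)$, shifted by $-1$, modulo reflection. The class with $j$ vertices of degree 1 and $j-1$ edges is multiplied by $(-1)^{j-1}$ under reflection. So $H_*(L_{00})=\bigoplus_{i\geq0}\QQ[4i+1]$, and (\ref{L}) gives
\[
H_*(L/L_{00})\cong\QQ\oplus\bigoplus_{i\geq0}\QQ[4i+2]\oplus\bigoplus_{j\geq0}\QQ[2j].
\]

Filter $L_0/L_{00}$ by the number $n\geq3$ of legs, as in Proposition \ref{generators}. The graded pieces compute $H_*(\overline M_{0,n},\partial\overline M_{0,n})_{S_n}$. Since $M_{0,n}/S_n$ is rationally acyclic, this is spanned by the fundamental class. So $H_*(L_0/L_{00})=\bigoplus_{j\geq0}\QQ[2j]$. It remains to show that this injects into $H_*(L/L_{00})$.

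Forgetting directions, and killing the trees that have a bivalent vertex of genus 0, gives a chain map from $L/L_{00}$ to $\LL_\QQ(C_*\overline M)$. Here $\overline M$ is the operad of Deligne--Mumford spaces. By the filtration just used, this map is a quasi-isomorphism on the subcomplexes of genus 0. In the target, the homology of that subcomplex is spanned by the one-vertex trees $[\overline M_{0,n}]$.

The operad $C_*\overline M$ is formal \cite{gnpr}, so $\LL_\QQ(C_*\overline M)\simeq\LL_\QQ(H_*\overline M)$. The classes $\kappa_j=\pi_*(e^{j+1})$ are additive under gluing. Hence they define cocycles on $\LL_\QQ(H_*\overline M)$, supported on one-vertex trees. Since $\kappa_{n-3}$ takes the value 1 on $[\overline M_{0,n}]$, the required injectivity follows. This proves Proposition \ref{twisted}.\qed

\section{The Computation of the Cotangent Complex}

\subsection{Unipotence}
Call a module over $A^{\otimes I}$ \emph{torsion} if it is torsion for each copy of $A$, and \emph{diagonal} if all the copies act in the same way. Let $\cG(I)$ be the smallest class that contains the torsion modules and the diagonal unipotent modules and is closed under subquotients, extensions and direct sums.

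\begin{lemma}\label{inG}
Each $H_k(\sT(I))$ lies in $\cG(I)$, where $A=H_0(\sT(\{1,2\}))$ acts at each leg by gluing.
\end{lemma}
\begin{proof}
The interior of $\cN(I,H)$ fibers over $\cT_g$, and the fiber is a torus bundle over a configuration space of the surface. By the Gysin sequence and the spectral sequence of \cite{totaro}, the homology of the fiber has an invariant filtration with algebraic quotients of bounded size. By Theorem \ref{torelli} and Lemma \ref{criterion}, $M_k=H_k(\sT(I))$ is therefore algebraic in large genus, with constituents of bounded size. So it has a filtration of the form (\ref{graded}).

Consider the class of graded $\QQ[s_i:i\in I]$-modules on which all the $s_i-s_{i'}$ are nilpotent in large genus. It is closed under subquotients and extensions. By Section 5.1, it contains $\bigoplus_gH_k(\Gamma_g^I,H_\QQ^{\otimes d})$. By Borel's theorem, the Hochschild--Serre spectral sequence converging to these groups has
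\[
E^2_{p,q}=H_p(\Sp_g(\ZZ))\otimes\bigl(M_q(H)\otimes H_\QQ^{\otimes d}\bigr)_{\Sp(H)}
\]
in large genus. By induction on $q$, each $E^2_{0,q}$ lies in the class. For $d=|\lambda|$, the multiplicity module $N_\lambda$ is a subquotient of $E^2_{0,q}$, so it lies in the class too. Now filter $N_\lambda$ by the powers of the ideal generated by the $s_i-s_{i'}$. In large genus, this refines (\ref{graded}) to a finite filtration with diagonal unipotent quotients.
\end{proof}

\begin{proposition}\label{unipotent}
The homology of $\LL(\sP)$ is unipotent.
\end{proposition}
\begin{proof}
The classes $\cG$ have two properties.
\begin{enumerate}
\item[(i)] If two modules in $\cG$ are tensored over $A$ along one leg of each, then the homology of the result lies in $\cG$ for the remaining legs.
\item[(ii)] If $N\in\cG(Y)$, then $A\otimes_{A^{\otimes Y}}N$ has unipotent homology.
\end{enumerate}
It is enough to check these on torsion modules and diagonal unipotent modules. If one of the inputs is torsion, so is the output. Otherwise both follow from Proposition \ref{tensor}. For (ii), note that when $N$ is diagonal, $A\otimes_{A^{\otimes Y}}N$ is the tensor product over $A$ of $N$ and $|Y|-1$ copies of $A\otimes_{A\otimes A}A$.

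Let $\cD$ now be the category attached to the homology operad $H_*\sT$. Let $N$ be a $\cD$-module with $N(I)\in\cG(I)$ for all $I$. We show by induction on $p$ that $\Tor_p^\cD(A,N)$ is unipotent. The map
\[
N'=\bigoplus_Y\cD(Y,-)\otimes_{A^{\otimes Y}}N(Y)\longrightarrow N
\]
is onto on $H_0$. By (i) and Lemma \ref{inG}, the homology modules of its homotopy fiber again take values in $\cG$. By (ii), $A\otimes_\cD N'$ has unipotent homology. The long exact sequence gives the inductive step.

Take $N=H_*\sT\otimes\bar t$. Lemma \ref{tor} and the K\"unneth spectral sequence show that $\LL_A(\sT)$ has unipotent homology. The kernel of $\LL_A(\sT)\to\LL(\sP)$ is a complex of sums of copies of $A$, so the same holds for $\LL(\sP)$.
\end{proof}

\subsection{Composition Factors}
Choose a quasi-free resolution $\sA=\sP^+\otimes\Sym(G)$ of $A$. We take $G$ to be projective, with $-1$ acting trivially. Since $H_0(\sP^+)=A$, we can also take $G$ in degrees at least 2.

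For a complex $M$ of $A$-modules, choose a resolution $M'$ by free $\sA$-modules on projective generators, and put
\[
\overline\Phi M=\QQ\otimes_{\Phi\sA}\Phi M'.
\]
The functor $\overline\Phi$ carries $\otimes_A$ to $\otimes_\QQ$, and $\overline\Phi\LL(\sP)\simeq L/L_0$.

\begin{lemma}\label{detect}
If $M$ is a unipotent module, then $\overline\Phi M$ has homology only in degree 0. As a functor of $V$, this homology has one summand $S_\lambda V$ for each composition factor $V_\lambda$ of $M(H_\infty)$. Moreover,
\[
H_*\bigl(\overline\Phi\LL(A)\bigr)\cong\QQ\oplus\Lambda^2V\oplus\bigoplus_{i\geq0}\QQ[4i+2].
\]
\end{lemma}
\begin{proof}
Let $\sigma\in H_0(\Phi\sA)$ be the generator of genus 1 and weight 0. It maps to $1\in\QQ$, so we may invert it. This replaces homology by stable homology. In particular, $\overline\Phi$ kills torsion modules.

In large genus, the coinvariants of $H_\QQ^{\otimes n}$ have a basis indexed by perfect matchings, and the product is the disjoint union of matchings. With Borel's theorem, this gives
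\[
H_*(\Phi\sA)[\sigma^{-1}]=\QQ[\sigma^{\pm1}]\otimes\Sym\Bigl(\Lambda^2V\oplus\bigoplus_{i\geq0}\QQ[4i+2]\Bigr).
\]
The last claim follows. In the same way, the stable homology for $M=V_\lambda$ is the free module on $S_\lambda V$ over this ring, because no two slots of a traceless tensor can be matched with each other. So $\overline\Phi V_\lambda\simeq S_\lambda V$. The case of a general unipotent module follows from Section 3.
\end{proof}

Let $\sQ$ be the homotopy fiber of $\LL(\sP)\to\LL(A)$. By Proposition \ref{generators}, its homology in genus 1 is $\bigoplus_{j\geq1}\Sym^j\beta_\QQ[2j]$. So the $A$-module structure gives maps $E_j\to H_{2j}(\sQ)$.

\begin{proposition}\label{identify}
For $j\geq1$, the map $E_j\to H_{2j}(\sQ)$ is onto with kernel $R_j$ in large genus. Every other homology module of $\sQ$ vanishes in large genus.
\end{proposition}
\begin{proof}
The map $\overline\Phi\LL(\sP)\to\overline\Phi\LL(A)$ is onto in homology. The generators of degree 0 come from genus 1. The others come from families of smooth curves, since $\mathrm{ch}_{2i+1}$ pulls back to a nonzero multiple of $\kappa_{2i+1}$ \cite{mumford}. By Proposition \ref{twisted} and Lemma \ref{detect},
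\[
H_*(\overline\Phi\sQ)\cong\bigoplus_{j\geq1}(S_jV\oplus S_{j+1,1}V)[2j].
\]
The complex $\sQ$ has finite type and unipotent homology. Apply Lemma \ref{detect} and Proposition \ref{finite}. In large genus, $H_{2j}(\sQ)$ has the two constituents $V_j$ and $V_{j+1,1}$, and the other homology modules vanish. In particular, $H_{2j}(\sQ)(H)$ has the same dimension as $F_j(H)=E_j(H)/R_j(H)$. So it suffices to show that the kernel of $E_j\to H_{2j}(\LL(\sP))$ is contained in $R_j$.

Fix $H$ and two linear forms $\xi,\eta:H\to\ZZ$. The functionals $\xi^j\otimes(\xi\wedge\eta)$ span the dual of $F_j(H)$. We will construct a functional on $H_{2j}(\LL(\sP))(H)$ whose value on $(\beta,u)\in E_j(H)$ is
\begin{equation}\label{functional}
\xi^j(u)\,(\xi\wedge\eta)(\theta_\beta).
\end{equation}

The bar construction $A\otimes_{\cD_\sT}\sT$, evaluated at $H$, computes the homology of a simplicial space $\cZ$. A simplex of $\cZ$ is a curve $C$ assembled in stages, whose homology is identified with a sublattice of $H$. Consider the continuous maps $C\to\RR/\ZZ$ that are harmonic on each component and represent $\xi$. They form a principal homogeneous space for $\RR/\ZZ$, and restriction to a connected subcurve is a bijection. (A string of rotations counts as a point.) So they define a circle bundle on $\cZ$. Let $c$ be its Chern class.

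Let $\sW$ be the bar--cobar resolution of $\sT$. For a vertex with lattice $H'\subset H$, let $m$ be the value of $\xi\wedge\eta$ on the symplectic element of $\Lambda^2H'$. This number is additive when the vertex splits. So forgetting the mark on a vertex and multiplying by $m$ gives a chain map
\[
\LL_A(\sT)(H)\simeq(A\otimes_{\cD_\sW}\sW^v)(H)\longrightarrow C_*(\cZ).
\]
It vanishes when the marked vertex has genus 0, so it descends to $\LL(\sP)(H)$. Our functional is the pullback of $c^j$.

To evaluate it on $H_{2j}(X(\beta))$, let $\cZ_\beta\subset\cZ$ consist of the simplices whose first stage has lattice $\beta$ and whose later pieces have genus 0. The restriction of our map to $X(\beta)$ is $(\xi\wedge\eta)(\theta_\beta)$ times the canonical equivalence $X(\beta)\simeq C_*(\cZ_\beta)$. This equivalence commutes with the maps to $C_*(\cR)$. So the identification in Proposition \ref{generators} is induced by the map $\cZ_\beta\to B(\beta_\RR/\beta)$ that classifies the elliptic component. The circle bundle on $\cZ_\beta$ is associated to this torus bundle by $\xi$. This gives (\ref{functional}).
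\end{proof}

\section{The Computation of \texorpdfstring{$H_k(\cJ_g^c)$}{the Homology of the Jacobian Locus}}

We now correct the model $\sP^+$ in genus 1. Let $\sS=\sP^+\otimes\Sym(G\oplus dG)$, where $G\oplus dG$ is acyclic. It is quasi-isomorphic to $\sP^+$, and it maps onto $\sA$. The kernel $\fa$ is generated by the elements $dy-d_\sA y$ for $y\in G$, and these are part of a free system of generators. Hence $\fa/\fa^2$ is a model for the homotopy fiber of $\LL(\sP^+)\to\LL(A)$. This fiber is the summand $\sQ^+$ of $\sQ$ on which $-1$ acts trivially. It carries the homology of $\sQ$ with $j$ even.

Let $\fa_1$ be the genus 1 part of $\fa$, and put $W=\fa_1[1]$. Then $A\otimes H_*(W)=E$. Form the Koszul complex
\[
\sJ'=\sS\otimes\Sym(W),
\]
in which $W$ cones off $\fa_1$. The complex $\fa_1$ is projective and $\h_1$ is contractible. So the map $\sS\to\sP^+\to\sJ$ extends to $\sJ'$. By Proposition \ref{generators} and Lemma \ref{recognition}, the extension $\sJ'\to\sJ$ is a quasi-isomorphism.

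Let $\fb$ be the ideal of $\sJ'$ generated by $\fa$ and $W$. Its powers give a filtration that is finite in each genus. The graded pieces are quasi-isomorphic to $\Sym^p_A(C)$, where $C$ is the cone of $A\otimes\fa_1\to\sQ^+$. Note that $C$ is concentrated in positive degrees.

\begin{lemma}\label{powers}
In each fixed degree and for large genus, the map $H_*(\Sym_A^pC)\to\Lambda^p_\perp E$ induced by $C\to A\otimes W$ is injective, with image $\Lambda^pR\cap\Lambda_\perp^pE$.
\end{lemma}
\begin{proof}
Any tensor product over $A$ of modules $F_j$ has finite type and unipotent homology. Its image under $\overline\Phi$ lies in degree 0. By Lemma \ref{detect} and Proposition \ref{finite}, its higher homology is negligible. This remains true if we include some of the free modules $E_j$ as factors.

The complex $R_{j_1}\otimes_A\cdots\otimes_AR_{j_p}$ is the total homotopy fiber of the cube formed by tensoring the maps $E_{j_s}\to F_{j_s}$. So its higher homology is also negligible. In large genus, its $H_0$ is the subspace of $E_{j_1}\otimes_A\cdots\otimes_AE_{j_p}$ that is killed by $\mu$ in every slot.

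By Proposition \ref{identify}, in each degree $H_*(C)$ maps isomorphically onto $R$ in large genus. So in each degree and for large genus, the K\"unneth spectral sequence for the $p$th tensor power of $C$ collapses. The $p$th tensor power of $E$ over $A$ is spanned by the tensors whose planes are mutually orthogonal. Since $E$ lies in odd degrees, taking $S_p$-coinvariants gives the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Reduction modulo $\fa$ is a map
\[
\rho:\sJ'\to\sA\otimes\Sym(W).
\]
The target is graded by word length in $W$, and its homology is $\Lambda_\perp E$. The map $\rho$ carries $\fb^p$ into word length at least $p$. Fix $k$ and let $g$ be large. By Lemma \ref{powers}, $\rho$ is injective in degrees at most $k$ on the first pages of the resulting spectral sequences. The spectral sequence of the target degenerates. So in the source, all differentials landing in degrees at most $k$ vanish. Thus $\rho$ is injective on $H_k$, and the associated graded of its image is the degree $k$ part of $\Lambda R\cap\Lambda_\perp E$.

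It remains to show that the image itself lies in $\Lambda R$. Write a cycle as $z=\sum z_p$, with $z_p\in\sS\otimes\Sym^p(W)$. Let $\delta$ be the part of the differential that lowers $p$. Then $\delta z_p$ lies in $\fa\otimes\Sym^{p-1}(W)$, and it is the boundary of $-z_{p-1}$ in $\sS\otimes\Sym^{p-1}(W)$. The map $H_*(\fa)\to H_*(\sS)$ is injective, since $\sA$ has no higher homology. So $\delta z_p$ already bounds in $\fa\otimes\Sym^{p-1}(W)$. Now reduce modulo $\fa^2$ and apply Proposition \ref{identify}. We find that the class of $\rho(z_p)$ is killed by $\mu$ in one slot. By antisymmetry, it lies in $\Lambda^pR$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The ten listed degrees are exactly the positive integers that are not sums of the numbers $5,9,13,\ldots$. Each $R_j$ is nonzero already in genus 2, since $E_j$ is infinite-dimensional there. So in any other degree we get a nonzero class by multiplying elements of $R$ that are supported in orthogonal sublattices. Its $\Sp_g(\ZZ)$-orbit involves infinitely many planes, so it spans an infinite-dimensional space.
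\end{proof}

\section{Constructing Elements of \texorpdfstring{$H_{4i+1}(\cJ_g^c)$}{the Homology in Degree 4i+1}}

Fix a plane $\beta$ with symplectic basis $a,b$. Let $Z_\beta\subset\cJ_g^c$ be the locus where $\beta$ is the homology of a factor. These loci form a locally finite family of closed sets. We first construct cohomology classes supported on $Z_\beta$.

Let $\xi:H\to\ZZ$ take the value 1 on $a$ and vanish on $b$ and on $\beta^\perp$. Let $\mathcal U\subset\cJ_g^c$ be the set of points at which $\xi$ is nonzero on exactly one indecomposable factor, and that factor has dimension at least 2. The decomposition at a nearby point is always coarser. So both $\mathcal U$ and $\mathcal U\sqcup Z_\beta$ are open.

For a point of $\mathcal U$, let $C_0$ be the smooth curve whose jacobian is the distinguished factor. Its framing is defined up to sign. Let $\mathcal B$ be the set of isomorphism classes of pairs consisting of a point of $\mathcal U$ and a harmonic map $f:C_0\to\RR/\ZZ$ that represents $\pm\xi$. It is a quotient of the corresponding principal $\mathrm O(2)$-bundle over the preimage of $\mathcal U$ in $\cT_g^c$.

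The equivalence relation is closed. Indeed, suppose that two convergent sequences are equivalent term by term. The moduli stack of stable curves is separated. So a subsequence of the isomorphisms between the curves $C_0$ converges to an isomorphism between their stable limits. This isomorphism matches the distinguished components and the maps $f$.

The period map is proper, so $\mathcal B$ is locally compact and Hausdorff. The group $\mathrm O(2)$ acts on it with quotient $\mathcal U$. The stabilizers are finite, because $C_0$ has finitely many automorphisms. So there is a rational Pontryagin class $p\in H^4(\mathcal U)$. Define $\alpha_\beta$ to be the image of $p^i$ under
\[
H^{4i}(\mathcal U)\to H^{4i+1}(\mathcal U\sqcup Z_\beta,\mathcal U)\cong H^{4i+1}(\cJ_g^c,\cJ_g^c-Z_\beta)\to H^{4i+1}(\cJ_g^c).
\]

\begin{proof}[Proof of Theorem \ref{cycles}]
Put $m=2i+1$. Choose a path $P_s$, $0\leq s\leq1$, of genus 1 curves with two analytically parametrized boundary circles, with the following properties.
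\begin{itemize}
\item $P_s$ is smooth for $0<s<1$.
\item $P_0$ and $P_1$ each consist of a standard flat cylinder with an elliptic tail.
\item The straight arcs across these two cylinders differ in homology by a class $y$ that remains nonzero when the boundary is capped off.
\end{itemize}
To get such a path, pinch a separating curve at $s=0$. At $s=1$, pinch its image under the mapping class that drags one boundary circle along $y$.

Let $P_{s,\vartheta}$ be obtained from $P_s$ by rotating both parametrizations through $\vartheta\in\RR/\ZZ$. Sew $P_{s_1,\vartheta_1},\ldots,P_{s_m,\vartheta_m}$ together in a cycle. This gives a curve of compact type and genus $m+1$. Multiply its jacobian by $g-m-1$ fixed elliptic curves. The monodromy in $\vartheta_k$ is a bounding pair map, so the family has a homology framing.

The period matrix does not depend on $\vartheta_k$ when $s_k\in\{0,1\}$. It is also unchanged when all the $\vartheta_k$ are rotated together. So we get a map
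\[
z:(S^2)^m/S^1\to\cJ_g^c.
\]
The source is an oriented manifold of dimension $4i+1$ away from $2^m$ cone points, whose links are $\mathbb{CP}^{2i}$. Thus $z$ is a cycle.

Choose the framing so that $a$ is the class of the sewing circles and $\beta$ is the homology of the flat torus at $s=(0,\ldots,0)$. At another cone point, the factor containing $a$ has homology $\langle a,b+\sum s_ky_k\rangle\neq\beta$, where $y_k$ is the copy of $y$ in the $k$th piece. Away from the cone points, that factor has dimension at least 2. So $z$ meets $Z_\beta$ only at $s=(0,\ldots,0)$.

The link of this point maps into $\mathcal U$. Over it, take $f$ to represent $\xi$, and normalize $f$ so that $f(t)-t$ has mean zero along the first sewing circle. This lifts the map $\mathbb{CP}^{2i}\to\mathcal U$ to a map $S^{4i+1}\to\mathcal B$ that is equivariant for the circle actions. Hence $p$ pulls back to the square of the hyperplane class, and $\alpha_\beta(z)=\pm1$.

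Thus every $\alpha_\beta$ is nonzero. A given cycle meets only finitely many of the loci $Z_\beta$, so it pairs to zero with all but finitely many $\alpha_\beta$. Since there are infinitely many planes, $H_{4i+1}(\cJ_g^c)$ is infinite-dimensional.
\end{proof}

\end{document}
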